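\documentclass{article}

\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\MF{\mathcal{MF}}
\def\wL{\widetilde{\mathcal{L}}}
\def\wG{\widetilde{\Gamma}}
\def\hor{\mathsf{h}}
\def\ind{\mathrm{ind}}
\def\Per{\mathrm{Per}}
\def\Im{\operatorname{Im}}
\def\scl{\mathrm{scl}}

\title{The Sharp Signature Bound for Surface Bundles over Surfaces}
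\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the signature and the Euler characteristic of an aspherical surface bundle over a surface satisfy $|\sigma|\leq\frac{5}{18}\chi$, and that the constant $\frac{5}{18}$ cannot be lowered. In particular, every Kodaira fibration has Chern slope at most $17/6$. We also determine the best constant in the canonical class inequality: a non-isotrivial family of stable curves of genus $g$ with $s$ singular fibers over a curve of genus $b$ satisfies $\omega^2\leq\frac{5}{6}(2g-2)(2b-2+s)$, and equality occurs for every $g\geq2$. The proofs rest on an integer invariant of triples of measured foliations, built from the discriminant of a quadratic differential.

The appendix collects the facts on quasimorphisms that we use.
\end{abstract}

\tableofcontents

\section{Introduction}

A surface bundle over a surface is a closed oriented four-manifold $E$ with a smooth fibration $E\to B$ whose base and fiber are closed oriented surfaces. Its Euler characteristic is the product of those of the base and the fiber. Its signature, on the other hand, can be nonzero, as Kodaira \cite{Kod} and Atiyah \cite{Ati} discovered. Their examples are \emph{Kodaira fibrations}: the map $E\to B$ is a non-isotrivial holomorphic submersion. For these, the Chern slope is
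\begin{equation}\label{eqn: slope}
\frac{c_1^2(E)}{c_2(E)}=2+\frac{3\sigma(E)}{\chi(E)}.
\end{equation}

In this paper we determine how large the ratio $|\sigma|/\chi$ can be. Kotschick \cite{Kot} used Seiberg--Witten theory to prove that $2|\sigma|\leq\chi$ for aspherical surface bundles, and Hamenst\"adt \cite{Ham} obtained $3|\sigma|\leq\chi$ by means of bounded cohomology. For Kodaira fibrations the latter bound is the Bogomolov--Miyaoka--Yau inequality, which Liu \cite{Liu} showed to be strict. In the other direction, Catanese and Rollenske \cite{CR} constructed Kodaira fibrations of slope $8/3$. The problem of finding the best upper bound, and in particular of deciding whether the slope can approach $3$, is discussed in \cite{LeB,CR,Cat}.

There is a parallel question for families with singular fibers. Vojta \cite{Voj} deduced from the Miyaoka--Yau inequality that a semistable family of genus $g$ curves with $s$ singular fibers over a curve of genus $b$ satisfies $\omega^2\leq(2g-2)(2b-2+s)$. This \emph{canonical class inequality} is strict, by results of Tan \cite{Tan} and Liu \cite{Liu}. We show that in both questions the Miyaoka--Yau bound is too large by a factor of exactly $6/5$.

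\subsection{Basic definitions}

If $E\to B$ is a surface bundle with fiber of genus $g$ and base of genus $h$, then $\chi(E)=4(g-1)(h-1)$. We set
\[
\nu=\sup\frac{3|\sigma(E)|}{\chi(E)},
\]
where the supremum runs over all surface bundles with $g,h\geq2$.

A \emph{stable family} of genus $g\geq2$ is a flat projective morphism $f\colon X\to B$ such that
\begin{itemize}
\item $B$ is a smooth connected projective curve;
\item every fiber is a stable curve of genus $g$, and the general fiber is smooth;
\item $f$ is not isotrivial.
\end{itemize}
We write $\omega_f$ for the relative dualizing sheaf. Its self-intersection $\omega_f^2$ does not change when $X$ is replaced by its minimal resolution. Near a node of a fiber, $X$ has an equation $xy=t^n$, where $t$ is a local coordinate on $B$. We call $n$ the \emph{thickness} of the node, and denote by $\delta(f)$ the sum of all thicknesses. Finally, if $B$ has genus $b$ and there are $s$ singular fibers, we put
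\[
k(f)=2b-2+s.
\]
This number is positive, because Teichm\"uller space is a bounded domain.

\subsection{Statement of the results}

\subsubsection{Surface bundles}

\begin{theorem}\label{thm: signature}
Let $E\to B$ be a surface bundle with fiber of genus $g\geq2$ and base of genus $h\geq1$. Then
\[
|\sigma(E)|\leq\frac{5}{18}\,\chi(E).
\]
\end{theorem}

We prove this in \S\ref{sec: signature}. By Equation \eqref{eqn: slope}, it has the following consequence.

\begin{corollary}\label{cor: Kodaira}
Every Kodaira fibration satisfies $c_1^2\leq\frac{17}{6}\,c_2$.
\end{corollary}

\begin{theorem}\label{thm: optimal}
The constant in Theorem \ref{thm: signature} is optimal. Equivalently, $\nu=5/6$.
\end{theorem}

Theorem \ref{thm: optimal} is proved in \S\ref{sec: stable}. It concerns smooth bundles, with both genera allowed to vary. We make no claim about the best constant for a fixed $g$, or about equality in Corollary \ref{cor: Kodaira}.

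\subsubsection{Stable families}

\begin{theorem}\label{thm: canonical class}
Every stable family $f$ of genus $g\geq2$ satisfies
\[
\omega_f^2\leq\frac{5}{6}\,(2g-2)\,k(f).
\]
Moreover, for every $g\geq2$ there is a stable family of genus $g$ for which equality holds.
\end{theorem}

This too is proved in \S\ref{sec: stable}. We can combine it with the slope inequality $g\,\omega_f^2\geq4(g-1)\deg f_*\omega_f$ of \cite{Xiao,CH} and with Noether's formula $12\deg f_*\omega_f=\omega_f^2+\delta(f)$.

\begin{corollary}\label{cor: Arakelov}
Every stable family $f$ of genus $g\geq2$ satisfies
\[
\deg f_*\omega_f\leq\frac{5g}{12}\,k(f)\qquad\text{and}\qquad\delta(f)\leq\frac{5(2g+1)}{3}\,k(f).
\]
\end{corollary}

Vojta's inequality gives the constants $g/2$ and $4g+2$ here. The first of these is the constant in Arakelov's inequality.

\subsubsection{The index of three measured foliations}

The discriminant of a holomorphic quadratic differential is homogeneous of degree $10g-10$, and takes values in a line bundle whose degree on the base of a surface bundle is $18\sigma$. Its argument can be followed continuously along the differentials with a given generic horizontal foliation. Comparing the resulting branches attaches an integer to a generic triple of measured foliations. The heart of the paper is Proposition \ref{prop: index bound}, which says that this integer has absolute value at most $5g-5$. To prove it, we rotate a quadratic differential and show that each saddle connection which becomes horizontal along the way contributes either $0$ or $1$ to a winding number.

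Several ingredients come from earlier work. The definition of the index is modeled on that of the Maslov index (see \cite{BG}), and Theorem \ref{thm: signature} is deduced from it in the manner of the Milnor--Wood inequality \cite{Mil,Wood}. The class of the discriminant was computed by Korotkin and Zograf \cite{KZ}. The passage of a saddle connection through the horizontal direction is the flip studied by Bridgeland and Smith \cite{BS}, and our count resembles Nakanishi's count of tropical signs along a sequence of mutations \cite{Nak}. The families giving equality in Theorem \ref{thm: canonical class} are Teichm\"uller curves, whose intersection numbers are known from \cite{EKZ,CM}.

\subsection{Conventions}

Algebraic varieties are defined over $\C$. We fix a closed oriented surface $S$ of genus $g$, and write $\Gamma$ for its mapping class group and $\cT$ for its Teichm\"uller space. We denote by $\cQ\to\cT$ the bundle of \emph{nonzero} holomorphic quadratic differentials, and by $\cD\subset\cQ$ the locus of those having a multiple zero. The space of nonzero measured foliations on $S$, up to isotopy and Whitehead moves, is $\MF$. A set is \emph{residual} if it contains a countable intersection of dense open sets.

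Surface bundles with fiber of genus $2$ have signature zero \cite{Mey}. Accordingly, in \S\ref{sec: discriminant} and \S\ref{sec: signature} we assume that $g\geq3$.

\section{The discriminant of a quadratic differential}\label{sec: discriminant}

In this section we express the signature in terms of the discriminant.

Let $\pi$ be the universal curve over the stack $\overline{\cM}_g$, let $\omega$ be its relative dualizing sheaf, and let
\[
\cL=\langle\omega^{\otimes2},\omega^{\otimes3}\rangle
\]
be the Deligne pairing \cite{Del}. This is a line bundle on $\overline{\cM}_g$ with $c_1(\cL)=6\,\pi_*(c_1(\omega)^2)$. We also write $\cL$ for the induced $\Gamma$-equivariant line bundle on $\cT$.

\begin{lemma}\label{lem: discriminant}
There is a $\Gamma$-equivariant holomorphic map $\Delta\colon\cQ\to\cL$ over $\cT$ with the following properties.
\begin{itemize}
\item[(i)] We have $\Delta(tq)=t^{10g-10}\Delta(q)$ for $t\in\C^*$. In particular, $\Delta(-q)=\Delta(q)$.
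\item[(ii)] The zero set of $\Delta$ is $\cD$.
\item[(iii)] Suppose that $q_0$ has one double zero and that its other zeros are simple. Near the double zero, write the differentials $q$ close to $q_0$ as $u(w,q)\,(w^2-a(q))\,dw^2$, where $u$ is a unit and $w$ is a suitably centered fiber coordinate. Then, near $q_0$, the map $\Delta$ is the product of $a$ and a nowhere vanishing section.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P\to\cM_g$ be the bundle of lines in $\pi_*\omega^{\otimes2}$. The universal curve over $P$ carries a tautological section of $\omega^{\otimes2}\otimes\cO_P(1)$, whose zero scheme $Z$ is finite and flat over $P$. The derivative of this section along the fibers is a well-defined section of $\omega^{\otimes3}\otimes\cO_P(1)$ on $Z$. Its norm from $Z$ to $P$ is a section of
\[
\big\langle\omega^{\otimes2}\otimes\cO_P(1),\ \omega^{\otimes3}\otimes\cO_P(1)\big\rangle\cong\cL\otimes\cO_P\big(5(2g-2)\big),
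\]
that is, a map $\Delta$ as in (i). The derivative vanishes exactly at multiple zeros, which gives (ii). In the situation of (iii), the simple zeros contribute units to the norm. On the remaining part $\{w^2=a\}$ of $Z$ the derivative is $2uw$, and its norm is a unit times $a$.
\end{proof}

\begin{notation}\label{not: extension}
Let $\cL^\times\to\cT$ be the complement of the zero section, and let $\wL$ be its universal cover. As $\cT$ is contractible, the deck group is infinite cyclic. We denote by $\zeta$ the generator given by one counterclockwise turn in a fiber, and we write $\ell+n$ for $\zeta^n\ell$ when $\ell\in\wL$ and $n\in\Z$. The lifts to $\wL$ of the elements of $\Gamma$ form a central extension
\begin{equation}\label{eqn: extension}
1\longrightarrow\langle\zeta\rangle\longrightarrow\wG\longrightarrow\Gamma\longrightarrow1.
\end{equation}
Equivalently, $\wG$ is the orbifold fundamental group of the $\C^*$-bundle $[\cL^\times/\Gamma]$ over $\cM_g$.
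\end{notation}

\begin{lemma}\label{lem: Euler number}
Let $E\to B$ be a surface bundle with fiber $S$ and monodromy $\rho\colon\pi_1(B)\to\Gamma$. The obstruction in $H^2(B,\Z)=\Z$ to lifting $\rho$ to $\wG$ is $\pm18\,\sigma(E)$.
\end{lemma}

\begin{proof}
A choice of complex structures on the fibers gives a map $B\to\cM_g$. Up to a universal sign, the class of \eqref{eqn: extension} is $c_1(\cL)$. The obstruction is therefore $\pm6\int_Ee^2$, where $e$ is the Euler class of the vertical tangent bundle. Since $p_1(E)=e^2$, the signature theorem gives $\int_Ee^2=3\sigma(E)$.
\end{proof}

\section{The signature bound}\label{sec: signature}

Here we define the index and deduce Theorem \ref{thm: signature} from a bound on it. The bound itself is established in \S\ref{sec: proof of bound}.

\subsection{Generic triples and their index}

For $q\in\cQ$, let $\hor(q)\in\MF$ be the horizontal foliation of $q$, with transverse measure $|\Im\sqrt q|$. The vertical foliation is then $\hor(-q)$. A pair $(F,F')$ of measured foliations \emph{fills} if $i(F,G)+i(F',G)>0$ for all $G\in\MF$, where $i$ is the intersection number. We rely on the following classical results.

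\begin{theorem}\label{thm: classical}
\leavevmode
\begin{itemize}
\item[(i)] {\rm(Hubbard--Masur \cite{HM})} The projection to $\cT$ and the map $\hor$ define a homeomorphism $\cQ\cong\cT\times\MF$.
\item[(ii)] {\rm(Gardiner--Masur \cite{GM})} The map $q\mapsto(\hor(q),\hor(-q))$ is a homeomorphism of $\cQ$ onto the open subset of $\MF\times\MF$ formed by the filling pairs.
\item[(iii)] {\rm(Thurston, see \cite{FLP})} The positive multiples of the invariant foliations of pseudo-Anosov classes are dense in $\MF$. Such a foliation forms a filling pair with every foliation that is not proportional to it.
\end{itemize}
\end{theorem}

\begin{notation}
For $F\in\MF$ we set $\cQ_F=\hor^{-1}(F)$. This space is contractible, by Theorem \ref{thm: classical}(i). We say that $F$ is \emph{regular} if $\cQ_F\cap\cD=\emptyset$. For a filling pair $(F,F')$, we write $q(F,F')$ for the corresponding differential. Thus $q(F',F)=-q(F,F')$.
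\end{notation}

If $F$ is regular, then $\Delta$ maps $\cQ_F$ to $\cL^\times$. A \emph{grading} of $F$ is a continuous lift $x\colon\cQ_F\to\wL$ of this map. Gradings exist, and any two gradings of $F$ differ by an integer. The group $\wG$ acts on the set of all gradings of regular foliations, with $\zeta x=x+1$.

\begin{definition}\label{def: index}
Let $x,x'$ be gradings of regular foliations $F,F'$ that form a filling pair, and let $q=q(F,F')$. Since $\Delta(q)=\Delta(-q)$, there is a unique integer $m(x,x')$ such that
\[
x(q)=x'(-q)+m(x,x').
\]
If $F_0,F_1,F_2$ are regular and pairwise filling, with gradings $x_0,x_1,x_2$, their \emph{index} is
\[
\ind(F_0,F_1,F_2)=m(x_0,x_1)+m(x_1,x_2)+m(x_2,x_0).
\]
\end{definition}

The function $m$ is $\wG$-invariant and satisfies
\begin{equation}\label{eqn: properties of m}
m(x',x)=-m(x,x'),\qquad m(x,\zeta^nx')=m(x,x')-n.
\end{equation}
Hence the index does not depend on the gradings, and it is alternating and $\Gamma$-invariant.

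We will only use the index for sufficiently general triples, which we describe in terms of periods. Let $q$ be a differential on a curve $C$, with set of zeros $Z$. If $q$ is not a square, let $\widehat C\to C$ be the double cover on which $\sqrt q$ is defined, let $\widehat Z$ be the preimage of $Z$, and let $H(q)$ be the anti-invariant part of $H_1(\widehat C,\widehat Z;\Q)$. If $q$ is a square, let $H(q)=H_1(C,Z;\Q)$. By Riemann--Hurwitz,
\begin{equation}\label{eqn: dimension}
\dim H(q)=
\begin{cases}
2g-2+|Z| & \text{if $q$ is not a square,}\\
2g-1+|Z|\leq4g-3 & \text{if $q$ is a square.}
\end{cases}
\end{equation}
Integration of $\sqrt q$ gives a linear map $\Per\colon H(q)\to\C$. On $\cQ\smallsetminus\cD$ we have $\dim H(q)=6g-6$, and the periods of a basis are local coordinates \cite{Vee}.

\begin{definition}\label{def: generic}
A differential $q\in\cQ\smallsetminus\cD$ is \emph{generic} if
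\begin{itemize}
\item no nonzero class in $H(q)$ has its period in $\R\cup i\R$;
\item any two $\Q$-linearly independent classes have $\R$-linearly independent periods.
\end{itemize}
A triple $(F_0,F_1,F_2)\in\MF^3$ is \emph{generic} if
\begin{itemize}
\item[(a)] for $j\neq l$, the pair $(F_j,F_l)$ fills and $q(F_j,F_l)$ is generic;
\item[(b)] for every $\theta\in\R$, the foliations $\hor(e^{i\theta}q(F_0,F_1))$ and $F_2$ form a filling pair.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem: residual}
The generic triples form a residual subset of $\MF^3$.
\end{lemma}

\begin{proof}
In period coordinates, the non-generic differentials form a countable union of proper real algebraic subsets. So the generic differentials are residual in $\cQ$. By Theorem \ref{thm: classical}(ii) and (iii), the space $\cQ$ is identified with a dense open subset of $\MF^2$. Hence (a) holds on a residual set.

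Among the triples for which $(F_0,F_1)$ fills, condition (b) is open, by compactness of the circle. To see that it is dense, fix $q=q(F_0,F_1)$. Foliations of $q$ in distinct directions have positive intersection number, so they are not proportional. Their projective classes therefore form an embedded circle in the sphere $\MF/\R_{>0}$ of dimension $6g-7$. This circle is closed and nowhere dense. By Theorem \ref{thm: classical}(iii), condition (b) holds for a dense set of $F_2$.
\end{proof}

\begin{proposition}\label{prop: index bound}
Let $(F_0,F_1,F_2)$ be a generic triple. Then $F_0,F_1,F_2$ are regular, and
\[
|\ind(F_0,F_1,F_2)|\leq5g-5.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: signature} assuming Proposition \ref{prop: index bound}]
The curve $y^{2h+1}=x(x-1)$ has genus $h$, and $x$ is totally ramified over $0,1,\infty$. Pulling back the two hemispheres, we decompose $B$ into $4h+2$ triangles. There are three vertices in all, and each triangle contains each of them once. Choose lifts $v_0,v_1,v_2$ of the vertices to the universal cover. An oriented edge $\epsilon$ from the $j$-th vertex to the $l$-th lifts to an edge from $v_j$ to $\gamma_\epsilon v_l$, for a unique $\gamma_\epsilon\in\pi_1(B)$. If a triangle $T$ has edges $\epsilon_{01},\epsilon_{12},\epsilon_{20}$, then $\gamma_{\epsilon_{01}}\gamma_{\epsilon_{12}}\gamma_{\epsilon_{20}}=1$.

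Let $\rho$ be the monodromy of $E$. By Lemma \ref{lem: residual} and Baire's theorem, there are $F_0,F_1,F_2\in\MF$ such that the triple
\[
\tau_T=\big(F_0,\ \rho(\gamma_{\epsilon_{01}})F_1,\ \rho(\gamma_{\epsilon_{01}}\gamma_{\epsilon_{12}})F_2\big)
\]
is generic for every triangle $T$. Choose a grading $x_j$ of each $F_j$. For an edge $\epsilon$ from $j$ to $l$, Equation \eqref{eqn: properties of m} shows that $\rho(\gamma_\epsilon)$ has a unique lift $\alpha_\epsilon\in\wG$ with
\[
m(x_j,\alpha_\epsilon x_l)=0,
\]
and that reversing $\epsilon$ inverts $\alpha_\epsilon$.

For a triangle $T$, put $\beta=\alpha_{\epsilon_{01}}\alpha_{\epsilon_{12}}$ and write $\beta\alpha_{\epsilon_{20}}=\zeta^{n_T}$. We compute the index of $\tau_T$ with the gradings $x_0,\alpha_{\epsilon_{01}}x_1,\beta x_2$. The first two terms vanish, and so
\[
\ind(\tau_T)=m(\beta x_2,x_0)=m(x_2,\zeta^{-n_T}\alpha_{\epsilon_{20}}x_0)=n_T.
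\]
The cochain $T\mapsto n_T$ represents the obstruction to lifting $\rho$ to $\wG$. Lemma \ref{lem: Euler number} and Proposition \ref{prop: index bound} now give
\[
18\,|\sigma(E)|\leq\sum_T|n_T|\leq(5g-5)(4h+2).
\]
Apply this to the pullback of $E$ along a connected $n$-sheeted cover of $B$. We obtain
\[
18\,n\,|\sigma(E)|\leq(5g-5)\big(4n(h-1)+6\big).
\]
Dividing by $n$ and letting $n\to\infty$ yields $18|\sigma(E)|\leq20(g-1)(h-1)=5\chi(E)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: index bound}}\label{sec: proof of bound}

We first identify the non-regular foliations that appear when a generic differential is rotated.

\begin{lemma}\label{lem: period space}
The $\Q$-vector space $\Im\Per(H(q))\subset\R$ depends only on $F=\hor(q)$.
\end{lemma}

We denote this space by $V(F)$. It is a countable set.

\begin{proof}
Away from its singular points, a measured foliation is given by a closed $1$-form, locally defined up to sign. Take a path which joins singular points and whose interior avoids them. Continuing the sign along the path and integrating the form, we get a real number, defined up to sign, which we call the height of the path. For the horizontal foliation of $q$, the $\Q$-span of all heights is $\Im\Per(H(q))$.

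This span is invariant under isotopy, so it remains to consider a Whitehead move collapsing a leaf segment $I$. A path can be perturbed to meet $I$ finitely many times. Its image after the collapse is a concatenation of paths between singular points, and its height is a signed sum of their heights. Conversely, a path for the collapsed foliation lifts to a path whose ends are singular points or lie on $I$. Sliding the latter along $I$ to a singular point does not change the height. Hence the two spans agree.
\end{proof}

Call $F\in\MF$ \emph{nodal} if it is the horizontal foliation of a differential which has one double zero, otherwise simple zeros, and no horizontal saddle connection. The only Whitehead moves available for such a foliation are the two ways of opening the four-pronged singularity into a leaf segment. After either of them, the only available move is to collapse that segment again. Consequently, every $p\in\cQ_F$ is of one of the following two kinds:
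\begin{itemize}
\item $p$ has one double zero, otherwise simple zeros, and no horizontal saddle connection;
\item $p$ has simple zeros and exactly one horizontal saddle connection, which joins two distinct zeros.
\end{itemize}
We denote by $K(p)$ the double zero in the first case, and the saddle connection in the second.

\begin{lemma}\label{lem: regular or nodal}
Let $q$ be a generic differential. Then $\hor(q)$ and $\hor(-q)$ are regular, and for every $\theta\in\R$ the foliation $\hor(e^{i\theta}q)$ is regular or nodal.
\end{lemma}

\begin{proof}
Let $F=\hor(e^{i\theta}q)$. The periods of $e^{i\theta}q$ are those of $q$ multiplied by $e^{i\theta/2}$. By genericity, $\dim V(F)\geq6g-7$, and $\dim V(F)=6g-6$ if $\theta\in\{0,\pi\}$.

Suppose that $F=\hor(p)$ with $p\in\cD$. Then $\dim H(p)\geq\dim V(F)\geq6g-7>4g-3$, because $g\geq3$. Since $p$ has at most $4g-5$ distinct zeros, Equation \eqref{eqn: dimension} forces it to have exactly $4g-5$, and
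\[
\dim H(p)=\dim V(F)=6g-7.
\]
This excludes $\theta\in\{0,\pi\}$. It also shows that $\Im\Per$ is injective on $H(p)$. A horizontal saddle connection would give a class with nonzero real period, so $p$ has none. Thus $F$ is nodal.
\end{proof}

Next we describe the discriminant near $\cQ_F$, for $F$ nodal. Let $p\in\cQ_F$, and choose a closed disc $D$ which contains $K(p)$ in its interior and contains no other zeros of $p$. Trivialize the universal curve smoothly near the point of $\cT$ under $p$. Every $q$ close to $p$ has two zeros in $D$, counted with multiplicity, so $\sqrt q$ is single-valued along $\partial D$. Set
\[
P(q)=\frac12\oint_{\partial D}\sqrt q.
\]
This defines a germ of continuous function at $p$. It is determined up to sign, and does not depend on $D$.

\begin{lemma}\label{lem: local}
There is a neighborhood of $p$ in $\cQ$ on which:
\begin{itemize}
\item[(i)] $\Delta$ is the product of $P$ and a nowhere vanishing continuous section;
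\item[(ii)] if the two zeros of $q$ in $D$ are distinct, they are joined inside $D$ by a saddle connection along which $\sqrt q$ has integral $\pm P(q)$.
\end{itemize}
In particular, $\Im P(q)\in V(\hor(q))$ on this neighborhood, and $P(p)$ is real.
\end{lemma}

\begin{proof}
Whenever an arc in $D$ joins the two zeros, shrinking $\partial D$ onto it shows that the integral of $\sqrt q$ along the arc is $\pm P(q)$. If $K(p)$ is a saddle connection, then it persists under small deformations, and neither $P$ nor $\Delta$ vanishes at $p$. This settles that case.

Suppose that $K(p)$ is a double zero, and use the notation of Lemma \ref{lem: discriminant}(iii). On a small circle around $w=0$ we have
\[
\sqrt q=\sqrt u\,\Big(w-\frac{a}{2w}+O(a^2)\Big)\,dw,
\]
whence $P=-\frac{\pi i}{2}\,a\,\big(\sqrt{u(0,q)}+O(a)\big)$. This proves (i). As $q\to p$, the flat distance between the two zeros tends to $0$, while their distance from $\partial D$ stays bounded below. A shortest path between them therefore lies in $D$. It meets no other zero, so it is a saddle connection. This proves (ii).
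\end{proof}

Fix a trivialization of the line bundle $\cL$ over $\cT$, not required to be equivariant, so that $\Delta$ becomes a complex-valued function. The winding number of $\Delta$ along a loop in $\cQ\smallsetminus\cD$ does not depend on this choice. We orient the boundary of a rectangle in the $(\theta,s)$-plane counterclockwise, so that its bottom side is traversed in the direction of increasing $\theta$.

\begin{lemma}\label{lem: positivity}
Let $q$ be a generic differential, and put $G_\theta=\hor(e^{i\theta}q)$. Let $\Phi\colon[0,\pi]\times[0,1]\to\cQ$ be a continuous map such that
\[
\hor(\Phi(\theta,s))=G_\theta,\qquad\Phi(\theta,0)=e^{i\theta}q,\qquad\Phi(\theta,1)\notin\cD
\]
for all $\theta$ and $s$. Then $\Delta\circ\Phi$ has no zero on the boundary of the rectangle, and its winding number along the boundary is non-negative.
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of those $\theta$ for which $\Phi(\theta,s)\in\cD$ for some $s$. It is compact. By Lemma \ref{lem: regular or nodal}, it contains neither $0$ nor $\pi$, which proves the first assertion.

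Fix $\theta_0\in\Theta$. Then $G_{\theta_0}$ is nodal, so a germ $\pm P$ is attached to each point $p_s=\Phi(\theta_0,s)$. We claim that these germs continue one another. Let $P$ be the germ attached to $p_{s_0}$. For $s$ near $s_0$, the continuous function $s\mapsto\Im P(p_s)$ takes values in the countable set $V(G_{\theta_0})$ and vanishes at $s_0$. It therefore vanishes identically. By Lemma \ref{lem: local}(ii), the two zeros of $p_s$ in $D$ either coincide or are joined in $D$ by a horizontal saddle connection. Hence $K(p_s)\subset D$, and $\pm P$ is also the germ attached to $p_s$. This proves the claim.

Choose the signs coherently along the interval $\{\theta_0\}\times[0,1]$. By compactness, the germs pull back to one continuous function $P(\theta,s)$ on a thin rectangle
\[
R=[\theta_0-\varepsilon,\theta_0+\varepsilon]\times[0,1],
\]
on which $\Delta\circ\Phi$ is the product of $P$ and a nowhere vanishing function. The numbers $P(\theta_0,0)$ and $P(\theta_0,1)$ are real and nonzero. We fix the overall sign so that $\ell=P(\theta_0,0)$ is positive. Along the bottom of $R$ we then have $P(\theta,0)=e^{i(\theta-\theta_0)/2}\ell$.

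For each fixed $\theta$, the continuous function $s\mapsto\Im P(\theta,s)$ takes values in the countable set $V(G_\theta)$, so it is constant. It follows that
\begin{equation}\label{eqn: imaginary part}
\Im P(\theta,s)=\ell\,\sin\frac{\theta-\theta_0}{2}\qquad\text{for all }(\theta,s)\in R.
\end{equation}
In particular, $\theta_0$ is isolated in $\Theta$, and so $\Theta$ is finite.

Now travel around $\partial R$, starting at $(\theta_0,0)$. By Equation \eqref{eqn: imaginary part}, the value of $P$ leaves the positive real axis and stays in the upper half-plane until it reaches $P(\theta_0,1)$. It then returns through the lower half-plane. The winding number of $\Delta\circ\Phi$ along $\partial R$ is therefore
\[
0\ \text{ if }P(\theta_0,1)>0,\qquad\qquad1\ \text{ if }P(\theta_0,1)<0.
\]
The winding number along the boundary of $[0,\pi]\times[0,1]$ is the sum of these contributions over $\Theta$.
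\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: index bound}]
The three foliations are regular by Lemma \ref{lem: regular or nodal}. Choose gradings $x_0,x_1,x_2$, and abbreviate $m(x_j,x_l)$ to $m_{jl}$. For $\theta\in[0,\pi]$, set
\[
q=q(F_0,F_1),\qquad G_\theta=\hor(e^{i\theta}q),\qquad r_\theta=q(G_\theta,F_2).
\]
The path $r_\theta$ exists by Definition \ref{def: generic}(b), and is continuous by Theorem \ref{thm: classical}(ii). We have $G_0=F_0$ and $G_\pi=F_1$. Moreover $-r_\theta\in\cQ_{F_2}$, so $r_\theta\notin\cD$.

The paths $e^{i\theta}q$ and $r_\theta$ have the same image in $\MF$. Since $\cQ\cong\cT\times\MF$ and $\cT$ is contractible, there is a map $\Phi$ as in Lemma \ref{lem: positivity} with $\Phi(\theta,1)=r_\theta$. We compute the winding number by lifting $\Delta\circ\Phi$ to $\wL$ along the boundary, starting from $x_0(q)$.
\begin{itemize}
\item Along the bottom side, $\Delta$ makes $5g-5$ counterclockwise turns in one fiber, by Lemma \ref{lem: discriminant}(i). The lift ends at $x_0(q)+5g-5=x_1(-q)+m_{01}+5g-5$.
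\item The right side maps to $\cQ_{F_1}$, so the lift follows $x_1$. Since $r_\pi=q(F_1,F_2)$, it ends at $x_2(-r_\pi)+m_{12}+m_{01}+5g-5$.
\item Along the top side we have $\Delta(r_\theta)=\Delta(-r_\theta)$, so the lift follows $x_2(-r_\theta)$. Since $-r_0=q(F_2,F_0)$, it ends at $x_0(r_0)+m_{20}+m_{12}+m_{01}+5g-5$.
\item The left side maps to $\cQ_{F_0}$, so the lift follows $x_0$. It ends at $x_0(q)+\ind(F_0,F_1,F_2)+5g-5$.
\end{itemize}
By Lemma \ref{lem: positivity}, we get $\ind(F_0,F_1,F_2)\geq-(5g-5)$. The triple $(F_1,F_0,F_2)$ is also generic and has the opposite index, which gives the upper bound.
\end{proof}

\section{Stable families and optimality}\label{sec: stable}

This section proves Theorems \ref{thm: optimal} and \ref{thm: canonical class}. Both follow from the next two propositions, established in \S\ref{sec: extremal} and \S\ref{sec: comparison} respectively.

\begin{proposition}\label{prop: extremal}
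For every $g\geq2$ there is a stable family $f$ of genus $g$ with $\omega_f^2\geq\frac56(2g-2)k(f)$.
\end{proposition}

\begin{proposition}\label{prop: comparison}
Every stable family $f$ of genus $g\geq2$ satisfies $\omega_f^2\leq\nu\,(2g-2)\,k(f)$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm: optimal} and \ref{thm: canonical class} assuming Propositions \ref{prop: extremal} and \ref{prop: comparison}]
Theorem \ref{thm: signature} gives $\nu\leq5/6$, and the two propositions together give $\nu\geq5/6$. Proposition \ref{prop: comparison} then becomes the inequality of Theorem \ref{thm: canonical class}, and the families of Proposition \ref{prop: extremal} attain it.
\end{proof}

\subsection{Proof of Proposition \ref{prop: extremal}}\label{sec: extremal}

We use Teichm\"uller curves generated by quadratic differentials with simple zeros. The value of $\omega_f^2$ can be extracted from \cite{EKZ,CM}, but a direct computation is short.

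Choose a differential $q$ with simple zeros on a curve $C$ of genus $g$, with all periods in $\Q(i)$. Such differentials are dense in period coordinates. After rescaling $q$, integration of $\sqrt q$ from a zero defines a map
\[
C\longrightarrow(\C/2\Z[i])/\pm1\cong\P^1,
\]
under which $q$ is the pullback of a differential with four simple poles and no zeros. This map is branched only over the four poles. A point of ramification index $r$ over a pole is a point where $q$ has order $r-2$. Thus exactly $4g-4$ points over the poles have index $3$, and all the others have index $2$.

Now let the four branch points move. By the theory of admissible covers \cite{HaMu}, there is a finite cover $B\to\overline{\cM}_{0,4}$, \'etale over $\cM_{0,4}$ and of degree $e$ say, over which our map extends to a family of admissible covers
\[
p\colon X\longrightarrow Y=\overline{\cM}_{0,5}\times_{\overline{\cM}_{0,4}}B.
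\]
We may assume that the points of index $3$ form sections $Z_1,\dots,Z_{4g-4}$. These are disjoint and avoid the nodes. Let $D_1,\dots,D_4\subset Y$ be the marked sections. Since $p$ is logarithmically \'etale, we have a numerical equivalence
\[
\omega_{X/B}\equiv p^*\Big(\omega_{Y/B}+\frac12\sum_jD_j\Big)+\frac12\sum_lZ_l.
\]

The surface $\overline{\cM}_{0,5}$ is the blow-up of $\P^2$ at four points, fibered by the conics through them, and the marked sections are the exceptional curves $E_j$. If $L$ is the class of a line, the relative dualizing class is $L-\sum E_j$ and the fiber class is $2L-\sum E_j$. Hence $\omega_{Y/B}+\frac12\sum D_j$ is numerically $e/2$ times a fiber. Moreover $D_j^2=-e$, and so $Z_l^2=-e/3$.

It follows that $\omega_{X/B}$ has non-negative degree on each component of each fiber, so that the fibers are semistable. It also follows that
\[
\omega_{X/B}^2=(4g-4)\Big(\frac e2-\frac e{12}\Big)=\frac56\,(2g-2)\,e.
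\]
Let $f$ be the stable model of $X\to B$. It has the same $\omega^2$, and it is not isotrivial because this number is positive. Its singular fibers lie over the boundary of $\overline{\cM}_{0,4}$, so $k(f)\leq e$. This proves Proposition \ref{prop: extremal}. \qed

\subsection{Proof of Proposition \ref{prop: comparison}}\label{sec: comparison}

We first prove the inequality with an error term coming from the nodes. We then make that term negligible by passing to covers of the fibers. Recall that $0<\nu\leq5/6$, by \cite{Kod} and Theorem \ref{thm: signature}.

\begin{lemma}\label{lem: error term}
Let $f$ be a stable family of odd genus $g\geq3$ with at least one singular fiber. If all nodes of all fibers are non-separating, then
\[
6\,\omega_f^2\leq\big(6\nu(2g-2)+1\big)\,k(f)+9\,\delta(f).
\]
\end{lemma}

\begin{proof}
Suppose that $\zeta^n$, with $n>0$, is a product of $h\geq2$ commutators in $\wG$. The image of this relation in $\Gamma$ defines a surface bundle over a surface of genus $h$. It has $18|\sigma|=n$ by Lemma \ref{lem: Euler number}, and so $n\leq6\nu(2g-2)(2h-2)$. By Lemma \ref{lem: Bavard}, there is a homogeneous quasimorphism $\phi$ on $\wG$ with $\phi(\zeta)=1$ and defect
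\[
D\leq6\nu(2g-2)+1\leq6(2g-2).
\]

The line bundle $\cL$ is trivial on a small versal deformation space of a stable curve. A trivialization lifts the loops around the boundary divisors to commuting elements of $\wG$, one for each node. The curves with a non-separating node form an irreducible divisor in $\overline{\cM}_g$. Its preimage in the $\C^*$-bundle of $\cL$ is also irreducible, and the elements attached to non-separating nodes are meridians of this preimage. They are therefore all conjugate in $\wG$. Let $a$ be the common value of $\phi$ on them.

The pullback of $\cL$ to the base $B$ of $f$ has degree $6\omega_f^2$. Choose a continuous section of it which vanishes at a single point, over which the fiber is smooth. Away from this point and from the critical values of $f$, the section lifts the monodromy to $\wG$. We obtain a relation
\[
[u_1,v_1]\cdots[u_b,v_b]\,c_1\cdots c_s=\zeta^{-6\omega_f^2}.
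\]
Here $c_j$ is conjugate to the product of the commuting elements attached to the nodes of the $j$-th singular fiber, each raised to the thickness of its node. Thus $\sum_j\phi(c_j)=a\,\delta(f)$, and Lemma \ref{lem: surface relation} gives
\begin{equation}\label{eqn: quasimorphism bound}
\big|\,6\,\omega_f^2+a\,\delta(f)\,\big|\leq D\,k(f).
\end{equation}

It remains to prove that $|a|\leq9$. Since $a$ does not depend on $f$, we may do this by applying \eqref{eqn: quasimorphism bound} to one family. Put $n=g+1$, which is even, and consider
\[
y^2=(x^n-1)(x^n-t^n),\qquad t\in\P^1.
\]
More precisely, blow up $\P^1\times\P^1$ at the two $n$-fold points $(0,0)$ and $(\infty,\infty)$ of the branch curve, and take the double cover branched along the strict transform. This is a stable family $f_0$ of genus $g$, with the following singular fibers.
\begin{itemize}
\item For $t^n=1$, two rational curves meeting at $n$ nodes of thickness $2$.
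\item For $t=0$ and $t=\infty$, two curves of genus $n/2-1$ meeting at two nodes.
\end{itemize}
All nodes are non-separating, $k(f_0)=n$, and $\delta(f_0)\geq2n^2$. The formula for the canonical class of a double cover gives $\omega_{f_0}^2=2n(n-2)-(n-2)^2=n^2-4$. As $D\leq12n$, inequality \eqref{eqn: quasimorphism bound} yields $2n^2|a|\leq6n^2+12n^2$.
\end{proof}

\begin{lemma}\label{lem: covers}
Let $f\colon X\to B$ be a stable family of genus $g\geq2$ with at least one singular fiber, and let $N\geq1$. There are integers $d\geq N$ and $e\geq1$, and a stable family $f'$ of genus $g'$ satisfying the hypotheses of Lemma \ref{lem: error term}, such that
\[
2g'-2=d\,(2g-2),\qquad k(f')=e\,k(f),\qquad\omega_{f'}^2=de\,\omega_f^2,\qquad\delta(f')\leq\frac{de}{N^2}\,\delta(f).
\]
\end{lemma}

\begin{proof}
The group $\pi_1(S)$ is residually finite, and there are finitely many $\Gamma$-orbits of essential simple closed curves. Hence there is a characteristic subgroup $\Pi\subset\pi_1(S)$, of finite index $d$, such that every essential simple closed curve has order at least $N$ in $\pi_1(S)/\Pi$. We take $\Pi$ inside the kernel of $\pi_1(S)\to H_1(S,\Z/2)$. Then $d$ is even, and $g'=d(g-1)+1$ is odd.

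We check that every lift of an essential simple closed curve $c$ to the cover defined by $\Pi$ is non-separating. A lift of a non-separating curve to any finite cover is nonzero in homology, and hence non-separating. So it suffices to treat a separating curve $c$ and the mod $2$ homology cover. If $c$ cuts $S$ into pieces of genera $g_1,g_2\geq1$, the graph dual to its preimage in that cover is the complete bipartite graph on $2^{2g_2}$ and $2^{2g_1}$ vertices. No edge disconnects this graph.

Let $X^\circ\to B^\circ$ be the union of the smooth fibers. The group $\pi_1(B^\circ)$ is free, so $\pi_1(X^\circ)=\pi_1(S)\rtimes\pi_1(B^\circ)$. The subgroup $\Pi\rtimes\pi_1(B^\circ)$ defines a finite \'etale cover $W\to X^\circ$ of degree $d$, with connected fibers over $B^\circ$. Since $B^\circ$ is hyperbolic, there is a connected cover $B'\to B$, \'etale over $B^\circ$, whose ramification indices over $B\smallsetminus B^\circ$ are all divisible by $d!$. Let $e$ be its degree. Define $p\colon X'\to X\times_BB'$ to be the normalization in the pullback of $W$, and let $f'\colon X'\to B'$ be the projection.

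By Abhyankar's lemma and purity of the branch locus, $p$ is \'etale away from the nodes. A punctured neighborhood of a node $xy=t^n$ of $X\times_BB'$ has cyclic fundamental group of order $n$, generated by the vanishing cycle. Let $r\geq N$ be the order of this cycle in $\pi_1(S)/\Pi$. Then $r$ divides $n$, there are $d/r$ points of $X'$ over the node, and near each of them
\[
uv=t^{n/r},\qquad x=u^r,\qquad y=v^r.
\]
Consequently, the fibers of $f'$ are nodal and $\omega_{f'}$ is the pullback of $\omega_f$. So $f'$ is a stable family with $\omega_{f'}^2=de\,\omega_f^2$ and $k(f')=e\,k(f)$. Its vanishing cycles are lifts of those of $f$, so its nodes are non-separating. Finally, the points over a node of thickness $n$ contribute $nd/r^2$ to $\delta(f')$, and the thicknesses in $X\times_BB'$ add up to $e\,\delta(f)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: comparison}]
If $f\colon X\to B$ is smooth, then $\omega_f^2=3\sigma(X)$ and $(2g-2)k(f)=\chi(X)$, so the claim holds by the definition of $\nu$. Otherwise, apply Lemma \ref{lem: error term} to the family $f'$ of Lemma \ref{lem: covers}, and divide by $de$. We get
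\[
6\,\omega_f^2\leq\Big(6\nu(2g-2)+\frac1N\Big)k(f)+\frac{9}{N^2}\,\delta(f).
\]
Letting $N\to\infty$ finishes the proof.
\end{proof}

\appendix

\section{Quasimorphisms}\label{sec: appendix}

We record two standard facts, for which \cite{Cal} is a general reference. A \emph{homogeneous quasimorphism} on a group $G$ is a function $\phi\colon G\to\R$ which satisfies $\phi(u^n)=n\phi(u)$ for all $n\in\Z$, and whose \emph{defect}
\[
D=\sup_{u,v\in G}|\phi(uv)-\phi(u)-\phi(v)|
\]
is finite. Such a function is invariant under conjugation, is additive on commuting elements, and has absolute value at most $D$ on commutators.

\begin{lemma}\label{lem: surface relation}
Let $\phi$ be a homogeneous quasimorphism of defect $D$. Suppose that the element
\[
y=[u_1,v_1]\cdots[u_b,v_b]\,c_1\cdots c_s
\]
is central, where $s\geq1$ and $2b-2+s>0$. Then
\[
\Big|\phi(y)-\sum_{j=1}^s\phi(c_j)\Big|\leq(2b-2+s)\,D.
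\]
\end{lemma}

\begin{proof}
Since $y$ is central, $\phi(yc_s^{-1})=\phi(y)-\phi(c_s)$. The element $yc_s^{-1}$ is a product of $b+s-1$ factors, so its value differs from the sum of their values by at most $(b+s-2)D$. The $b$ commutators among these factors contribute at most $bD$ in absolute value.
\end{proof}

\begin{lemma}\label{lem: Bavard}
Let $\zeta\in G$ and $M>0$. Suppose that $n\leq M(2h-2)$ whenever $\zeta^n$, with $n>0$, is a product of $h\geq2$ commutators. Then $G$ carries a homogeneous quasimorphism $\phi$ with $\phi(\zeta)=1$ and defect at most $M+1$.
\end{lemma}

\begin{proof}
If no positive power of $\zeta$ lies in $[G,G]$, there is a homomorphism $G\to\R$ sending $\zeta$ to $1$. Otherwise, the stable commutator length $\scl(\zeta)$ is the infimum of $h/n$ over all expressions as in the statement, so $\scl(\zeta)\geq1/(2M)$. Bavard's duality theorem \cite{Bav} says that $\scl(\zeta)$ is the supremum of $|\phi(\zeta)|/(2D)$ over all homogeneous quasimorphisms $\phi$ of nonzero defect $D$. Choose one for which this ratio is at least $1/(2M+2)$, and rescale it.
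\end{proof}

\begin{thebibliography}{HaMu82}

\bibitem[Ati69]{Ati} M.~F. Atiyah, \emph{The signature of fibre-bundles}, Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969, 73--84.

\bibitem[BG92]{BG} J.~Barge and \'E.~Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. \textbf{294} (1992), 235--265.

\bibitem[Bav91]{Bav} C.~Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. (2) \textbf{37} (1991), 109--150.

\bibitem[BS15]{BS} T.~Bridgeland and I.~Smith, \emph{Quadratic differentials as stability conditions}, Publ. Math. IH\'ES \textbf{121} (2015), 155--278.

\bibitem[Cal09]{Cal} D.~Calegari, \emph{scl}, MSJ Memoirs, vol.~20, Mathematical Society of Japan, 2009.

\bibitem[Cat17]{Cat} F.~Catanese, \emph{Kodaira fibrations and beyond: methods for moduli theory}, Jpn. J. Math. \textbf{12} (2017), 91--174.

\bibitem[CR09]{CR} F.~Catanese and S.~Rollenske, \emph{Double Kodaira fibrations}, J. Reine Angew. Math. \textbf{628} (2009), 205--233.

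\bibitem[CM14]{CM} D.~Chen and M.~M\"oller, \emph{Quadratic differentials in low genus: exceptional and non-varying strata}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 309--369.

\bibitem[CH88]{CH} M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{21} (1988), 455--475.

\bibitem[Del87]{Del} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987), 93--177.

\bibitem[EKZ14]{EKZ} A.~Eskin, M.~Kontsevich and A.~Zorich, \emph{Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow}, Publ. Math. IH\'ES \textbf{120} (2014), 207--333.

\bibitem[FLP79]{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem[GM91]{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

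\bibitem[Ham20]{Ham} U.~Hamenst\"adt, \emph{Signature of surface bundles and bounded cohomology}, preprint, 2020.

\bibitem[HaMu82]{HaMu} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--86.

\bibitem[HM79]{HM} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979), 221--274.

\bibitem[Kod67]{Kod} K.~Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. \textbf{19} (1967), 207--215.

\bibitem[KZ13]{KZ} D.~Korotkin and P.~Zograf, \emph{Tau function and the Prym class}, Contemp. Math. \textbf{593} (2013), 241--261.

\bibitem[Kot98]{Kot} D.~Kotschick, \emph{Signatures, monopoles and mapping class groups}, Math. Res. Lett. \textbf{5} (1998), 227--234.

\bibitem[LeB00]{LeB} C.~LeBrun, \emph{Diffeomorphisms, symplectic forms and Kodaira fibrations}, Geom. Topol. \textbf{4} (2000), 451--456.

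\bibitem[Liu96]{Liu} K.~Liu, \emph{Geometric height inequalities}, Math. Res. Lett. \textbf{3} (1996), 693--702.

\bibitem[Mey73]{Mey} W.~Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. \textbf{201} (1973), 239--264.

\bibitem[Mil58]{Mil} J.~Milnor, \emph{On the existence of a connection with curvature zero}, Comment. Math. Helv. \textbf{32} (1958), 215--223.

\bibitem[Nak11]{Nak} T.~Nakanishi, \emph{Periodicities in cluster algebras and dilogarithm identities}, Representations of Algebras and Related Topics, European Mathematical Society, 2011, 407--443.

\bibitem[Tan95]{Tan} S.-L. Tan, \emph{The minimal number of singular fibers of a semistable curve over $\P^1$}, J. Algebraic Geom. \textbf{4} (1995), 591--596.

\bibitem[Vee90]{Vee} W.~A. Veech, \emph{Moduli spaces of quadratic differentials}, J. Analyse Math. \textbf{55} (1990), 117--171.

\bibitem[Voj88]{Voj} P.~Vojta, \emph{Diophantine inequalities and Arakelov theory}, appendix to S.~Lang, Introduction to Arakelov Theory, Springer, 1988, 155--178.

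\bibitem[Woo71]{Wood} J.~W. Wood, \emph{Bundles with totally disconnected structure group}, Comment. Math. Helv. \textbf{46} (1971), 257--273.

\bibitem[Xia87]{Xiao} G.~Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. \textbf{276} (1987), 449--466.

\end{thebibliography}

\end{document}
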